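# Square roots of central values modulo 2: non-vanishing in level one and Silverman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the central $L$-value of every cuspidal Hecke eigenform of level one and weight divisible by 4 is non-zero. The same holds for every newform of 2-power level, trivial character and root number $+1$. We also prove Silverman's conjecture: every elliptic curve over $\mathbb Q$ has a positive proportion of prime quadratic twists of rank 0, and a positive proportion of rank 1.

## 1. Introduction

A *newform* is a normalized cuspidal newform $f$ of weight $2k\ge2$ with trivial character. The centre of $L(f,s)$ is $s=k$, and $\varepsilon(f)$ is the root number. For squarefree $d$, let $\chi_d$ be the character of $\mathbb Q(\sqrt d)$ and $f_d$ the newform attached to $f\otimes\chi_d$.

### 1.1. Level one

If $f$ has level one, then $\varepsilon(f)=(-1)^k$. It is a well-known conjecture that $L(f,k)\ne0$ whenever $k$ is even. The best previous results I know are these.

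- Conrey and Farmer [CF] showed that it follows from Maeda's conjecture. It has been verified this way for weights up to 12000 [GM].
- Iwaniec and Sarnak [IS] obtained non-vanishing for at least half of the forms, on average over the weight.
- In a single large weight, Luo [Lu] obtained a positive proportion, and Balkanova and Frolenkov [BF] obtained $1/5-o(1)$.
- For $k\equiv2\pmod4$ and a prime $\ell\equiv5\pmod 8$, Kohnen and Zagier [KZ, Cor. 2] showed that at least one $f$ has $L(f,k)L(f_\ell,k)\neq0$.

We prove the conjecture in a stronger form.

**Theorem A.** *Let $f$ be a newform of level $2^a$, with $a\ge0$. Let $n$ be one of the following:*

1. *$n=1$;*
2. *a prime congruent to $3$ or $5$ modulo $8$, or to $7$ modulo $16$;*
3. *the product of a prime $\equiv3$ and a prime $\equiv5\pmod 8$.*

*If $d\in\{\pm n,\pm2n\}$ and $\varepsilon(f_d)=+1$, then $L(f_d,k)\ne0$.*

**Corollary.** *Let $f$ be any newform of level one. If $k$ is even, then $L(f,k)\ne0$, and $L(f_\ell,k)\neq0$ for every prime $\ell\equiv5\pmod 8$. If $k$ is odd, then $L(f_{-\ell},k)\ne0$ for every prime $\ell\equiv3\pmod 8$.*

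In particular, the level one forms in a given weight class modulo 4 have infinitely many common non-vanishing quadratic twists. The proof gives no useful archimedean lower bound, so it has no consequence for Landau–Siegel zeros.

### 1.2. Prime twists

Silverman's conjecture, as stated in [KL, Conj. 1.1], says that for every elliptic curve $E/\mathbb Q$ there is a positive proportion of primes $\ell$ for which $E^{(\ell)}$ or $E^{(-\ell)}$ has rank 0, and likewise for positive rank.

The rank 0 part was known for conductor at most 100 [OS], and both parts were known for special classes of curves [CLTZ, KL]. See [CW] for other special newforms. For a general curve, one had rank 0 twists with a bounded number of prime factors [HL], and rank 1 twists by sums of two squares [HS]. A proof of Goldfeld's conjecture for elliptic curves has been announced [OA]; see also [BT]. That density statement does not constrain the primes, which have density zero.

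Let $f$ have level $N$, and let $S$ be a finite set of primes containing those dividing $2N$. A *family* $\mathcal C$ is the set of squarefree $e\equiv1\pmod4$, prime to $S$, with a prescribed sign and prescribed values $\chi_e(p)$ for $p\in S$. The root number
$$\varepsilon(f_e)=\chi_e(-N)\,\varepsilon(f)$$
has a constant value $\varepsilon(\mathcal C)$ on $\mathcal C$. Reversing the prescribed sign reverses $\varepsilon(\mathcal C)$. Put $\ell^*=(-1)^{(\ell-1)/2}\ell$.

**Theorem B.** *Let $f$ be any newform and $\mathcal C$ any family.*

1. *If $\varepsilon(\mathcal C)=+1$, the primes $\ell$ with $\ell^*\in\mathcal C$ and $L(f_{\ell^*},k)\ne0$ have positive lower density.*
2. *If $\varepsilon(\mathcal C)=-1$ and $k=1$, the primes $\ell$ with $\ell^*\in\mathcal C$ and $L'(f_{\ell^*},1)\ne0$ have positive lower density.*

By modularity and the Gross–Zagier–Kolyvagin theorem, this proves Silverman's conjecture for every $E/\mathbb Q$, with ranks exactly 0 and 1.

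### 1.3. The method and its sources

Our method resembles that of Hsieh and Yamana [HY]. They work with *square roots* of central values, realized as sums over CM classes of Fourier coefficients of one holomorphic form. These sums are the values of their theta elements. After the form is modified at $p$ by a local projector, integrality and the Hecke operators give $p$-adic relations among the square roots. Their relations change the conductor, from $D$ to $Dp^2$.

We work at $p=2$ and change the field, from $D$ to $D\ell$. Our projector cuts out a square class instead of an ordinary part, and we normalize the form only after projecting. Modulo 2, the operator relating $D$ to $D\ell^2$ has a square root, which relates $D$ to $D\ell$. In 2-power level these square roots generate an algebra of dimension at most four, with one spanning element for each odd class modulo 8. This gives Theorem A. In §6 we apply the mechanism to theta elements of Heegner points, and in §7 to the theta elements of [HY] themselves.

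Several ingredients come from elsewhere.

- Multiplying by $\theta\equiv1\pmod2$ to bring in Galois representations is due to Ono and Skinner [OS].
- Nicolas and Serre [NS] proved that $T_3$ and $T_5$ generate the level one Hecke algebra modulo 2. Bellaïche [Be] studied this algebra, and prime coefficients in integral weight, by pseudo-representations.
- Section 6 builds on Gross's ternary theta series [Gr] and on the reduction of Heegner points at inert primes, as in [Va].
- Trace identities that contract two primes into one are used for the 2-converse theorem in [OA, BT]. Ternary theta series attached to genus Heegner sums are also used in [OA]. No result of those two papers is used here.

## 2. Results used

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in $\overline{\mathbb Q}_2$. Let $v$ be the 2-adic valuation with $v(2)=1$, and let $\iota$ be complex conjugation. Let $G_M$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $M\infty$.

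**Half-integral weight** [Sh, SS]. Let $4\mid M$ and $k\ge1$. The space $M_{k+1/2}(M,\chi)$ has a basis of forms with algebraic coefficients. The coefficients of any such form lie in a number field and have bounded denominators.

Let $g=\sum c(n)q^n\in M_{k+1/2}(M,\chi)$. If $\psi$ is a real character modulo $M$, then $\sum\psi(n)c(n)q^n\in M_{k+1/2}(M^3,\chi)$. With $\theta=\sum_{n\in\mathbb Z}q^{n^2}$, we have $\theta g\in M_{k+1}(M,\chi\chi_{-1}^{k+1})$. For a prime $\ell\nmid M$, the $n$-th coefficient of $g|T(\ell^2)$ is
$$c(\ell^2n)+\chi(\ell)\Big(\frac{(-1)^kn}{\ell}\Big)\ell^{k-1}c(n)+\chi(\ell)^2\ell^{2k-1}c(n/\ell^2).\tag{1}$$

**Galois representations** (Deligne). Let $M$ be even. The operators $T_\ell$, for $\ell\nmid M$, are simultaneously diagonalizable on $M_{k+1}(M,\chi')$. Each system of eigenvalues is $\operatorname{tr}\rho(\mathrm{Frob}_\ell)$ for a continuous odd representation $\rho:G_M\to \mathrm{GL}_2(\overline{\mathbb Q}_2)$ with $\det\rho(\mathrm{Frob}_\ell)=\chi'(\ell)\ell^k$.

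**Tate's theorem** [Ta]. A continuous representation $G_2\to\mathrm{SL}_2(\overline{\mathbb F}_2)$ has trace zero. Hence a newform of 2-power level has $v(a_\ell(f))>0$ for every odd prime $\ell$.

**Friedberg–Hoffstein** [FH, Thm. B]. Let $S$ be a finite set containing the primes dividing $2N$, and fix a squarefree $d$. Consider the squarefree $e$ for which $e/d$ is positive and is a square in $\mathbb Q_p$ for every $p\in S$. On this set $\varepsilon(f_e)$ is constant. If it is $+1$, then $L(f_e,k)\ne0$ for infinitely many such $e$. If it is $-1$, then $L'(f_e,k)\ne0$ for infinitely many such $e$.

**Waldspurger** [W1, W2]. Suppose that $n_0>0$ is squarefree and $L(f_{n_0},k)\ne0$. Then there is an irreducible genuine cuspidal representation $\tilde\pi$ of the metaplectic cover of $\mathrm{SL}_2(\mathbb A)$ with the following properties.

- The $n_0$-th Fourier coefficient is not identically zero on $\tilde\pi$.
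- If $n$ is squarefree and the $n$-th coefficient is not identically zero on $\tilde\pi$, then $L(f_n,k)\ne0$.
- $\tilde\pi_\infty$ is holomorphic of lowest weight $k+\frac12$. For $\ell\nmid 2N$, $\tilde\pi_\ell$ is the unramified representation corresponding to $f$.

We need the classical form of the last result.

**Lemma 2.1.** *Let $S$ be a finite set containing the primes dividing $2N$. Let $n_0>0$ be squarefree and prime to $S$, with $L(f_{n_0},k)\neq0$. There is a form $g=\sum c(n)q^n\in M_{k+1/2}(M,\chi)$ with algebraic coefficients, where $8\mid M$ and $S$ is the set of primes dividing $M$, such that:*

*(a) $c(n_0)\ne0$;*

*(b) if $n$ is squarefree and $c(n)\ne0$, then $L(f_n,k)\ne0$;*

*(c) for $\ell\notin S$, we have $g|T(\ell^2)=\xi_\ell\, a_\ell(f)\,g$ with $\xi_\ell$ a root of unity.*

*Proof.* The $n_0$-th coefficient on $\tilde\pi$ is a product of non-zero local Whittaker functionals. Take the lowest weight vector at infinity and the spherical vector at each $\ell\notin S$. The local functionals are non-zero on these vectors, since $n_0$ is positive and squarefree.

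At $p\in S$, take any vector on which the functional is non-zero, and average it over the upper unipotent matrices with entries in $\mathbb Z_p$. This does not change the value of the functional. By smoothness we obtain a holomorphic form on some $\Gamma_1(M)$, with $M$ as stated and $c(n_0)\ne0$. One of its nebentypus components satisfies (a), (b) and (c).

Conditions (b) and (c) define a subspace over $\overline{\mathbb Q}$, so $g$ can be chosen with algebraic coefficients. ∎

For the level one conjecture itself, only indices $n\equiv1\pmod8$ matter. There one may take for $g$ Kohnen's eigenform of level 4, and the required properties are the main theorem of [KZ].

## 3. A square root of the Hecke operator

Let $8\mid M$, and let $g=\sum c(n)q^n\in M_{k+1/2}(M,\chi)$ have algebraic coefficients. Let $\Sigma$ be a coset of the squares in $(\mathbb Z/M)^\times$, viewed as a set of positive integers. Assume that $c$ is not identically zero on $\Sigma$.

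Call $n$ *minimal* if $n\in\Sigma$ and
$$v(c(n))=\min_{m\in\Sigma}v(c(m)).$$
The minimum exists and is finite. In particular, $c(n)\neq0$ for minimal $n$.

**Proposition 3.1.** *There are a finite field $\mathbb F$ of characteristic 2, a finite commutative $\mathbb F$-algebra $A$ generated by elements $T_\ell$ for $\ell\nmid M$, a non-zero linear form $\Lambda:A\to\mathbb F$, and a locally constant class function $t:G_M\to A$, with the following properties.*

**(P1)** *For squarefree $n\geq1$ prime to $M$, we have $\Lambda\big(\prod_{\ell\mid n}T_\ell\big)\ne0$ if and only if $n$ is minimal.*

**(P2)** *We have $t(\mathrm{Frob}_\ell)=T_\ell$ and $t(1)=t(\iota)=0$. With $\bar\chi$ the reduction of $\chi$,*
$$t(\sigma)t(\tau)=t(\sigma\tau)+\bar\chi(\tau)\,t(\sigma\tau^{-1}).$$

**(P3)** *If $g|T(\ell^2)=\lambda g$ with $v(\lambda)>0$, then $T_\ell^2=0$.*

*Proof.* Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_2$ containing all $c(n)$ and the values of $\chi$. Let $\mathbb F$ be its residue field. Choose a minimal $n_1$ and put
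$$g_\Sigma=c(n_1)^{-1}\sum_{n\in\Sigma}c(n)q^n\in\mathcal O[[q]].$$
The indicator function of $\Sigma$ is a linear combination of real characters modulo $M$, so $g_\Sigma\in M_{k+1/2}(M^3,\chi)$. Let $\bar g\in\mathbb F[[q]]$ be its reduction. The coefficient $a_n(\bar g)$ is non-zero exactly when $n$ is minimal.

Let $\mathcal M$ be the lattice of forms of weight $k+1$, level $M^3$ and character $\chi\chi_{-1}^{k+1}$ with $q$-expansion in $\mathcal O[[q]]$. It contains $\theta g_\Sigma$. This form also reduces to $\bar g$, because $\theta\equiv1\pmod2$.

Let $\mathbb T\subset\operatorname{End}\mathcal M$ be the $\mathcal O$-algebra generated by the $T_\ell$ with $\ell\nmid M$. It contains $T_n$ for every $n$ prime to $M$, and it acts on the reductions of elements of $\mathcal M$. Define
$$A=\mathbb T/\operatorname{Ann}(\bar g),\qquad \Lambda(T)=a_1(T\bar g).$$
Then $\Lambda(T_n)=a_n(\bar g)$ for $n$ prime to $M$. This proves (P1), and taking $n=n_1$ shows that $\Lambda\neq0$.

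The systems of eigenvalues embed $\mathbb T$ as a compact subring of a finite product $\prod_i\overline{\mathbb Q}_2$. Let $\rho_i$ be the corresponding Galois representations. The continuous function $(\operatorname{tr}\rho_i)_i$ sends $\mathrm{Frob}_\ell$ to $T_\ell$. By Chebotarev's theorem it takes values in $\mathbb T$. Let $t$ be its image in $A$.

We have $\operatorname{tr}\rho_i(1)=2$ and $\operatorname{tr}\rho_i(\iota)=0$. The $\rho_i$ have a common determinant, which reduces to $\bar\chi$. So (P2) follows from the identity
$$\operatorname{tr}(x)\operatorname{tr}(y)=\operatorname{tr}(xy)+\det(y)\operatorname{tr}(xy^{-1})$$
for invertible $2\times2$ matrices.

Finally, in characteristic 2 the operator $T_\ell$ acts on $q$-expansions by $a_n\mapsto a_{\ell n}+\bar\chi(\ell)a_{n/\ell}$. Applying it twice gives
$$a_n(T_\ell^2\bar g)=a_{\ell^2n}(\bar g)+\bar\chi(\ell)\,\mathbf 1_{\ell\nmid n}\,a_n(\bar g)+\bar\chi(\ell)^2a_{n/\ell^2}(\bar g).$$
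This is exactly the reduction of (1). Since $n\in\Sigma$ if and only if $\ell^2n\in\Sigma$, the equation $g|T(\ell^2)=\lambda g$ implies $g_\Sigma|T(\ell^2)=\lambda g_\Sigma$. If $v(\lambda)>0$, it follows that $T_\ell^2\bar g=0$. This is (P3). ∎

## 4. Proof of Theorem A

**Theorem 4.1.** *Let $M\ge8$ be a power of 2. Let $g=\sum c(m)q^m\in M_{k+1/2}(M,\chi)$ have algebraic coefficients. Suppose that $g|T(\ell^2)=\lambda_\ell g$ with $v(\lambda_\ell)>0$ for every odd prime $\ell$. Let $n$ be as in Theorem A, and suppose that $c(m)\ne0$ for some $m\equiv n\pmod8$. Then*
$$v(c(n))=\min_{m\equiv n\ (8)}v(c(m)),$$
*and in particular $c(n)\ne0$.*

*Proof.* The squares in $(\mathbb Z/M)^\times$ are the classes $\equiv 1\pmod 8$. So we can apply Proposition 3.1 to $\Sigma=\{m\equiv n\bmod 8\}$. The character $\chi$ has 2-power order, so $\bar\chi=1$.

Let $\mathfrak m\subset A$ be the ideal generated by the $T_\ell$. It is nilpotent, by (P3) and the finiteness of $A$. We have $A=\mathbb F+\mathfrak m$. By Chebotarev's theorem every value of $t$ is some $T_\ell$, and so lies in $\mathfrak m$.

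Replacing $\sigma$ by $\sigma\tau$ in (P2) gives
$$t(\sigma\tau^2)=t(\sigma)+t(\sigma\tau)\,t(\tau).\tag{2}$$
Hence $t\bmod\mathfrak m^2$ is invariant under the closed subgroup of $G_M$ generated by squares. The fixed field of this subgroup is the compositum of the quadratic fields unramified outside $2\infty$, which is $\mathbb Q(\zeta_8)$. Therefore $T_\ell\bmod\mathfrak m^2$ depends only on $\ell\bmod8$.

Put $X=T_3$ and $Y=T_5$. Since $t(1)=t(\iota)=0$, we obtain
$$T_\ell\equiv 0,\ X,\ Y,\ 0\pmod{\mathfrak m^2}\quad\text{for }\ell\equiv1,3,5,7\pmod 8\text{ respectively}.\tag{3}$$
By Nakayama's lemma, $\mathfrak m=(X,Y)$. As $X^2=Y^2=0$, we get $\mathfrak m^2=\mathbb F\,XY$ and $\mathfrak m^3=0$. Thus
$$A=\mathbb F+\mathbb FX+\mathbb FY+\mathbb FXY.$$

In (P1), these four spanning elements correspond to the integers $1,3,5,15$, which lie in distinct classes modulo 8. So $\Lambda$ vanishes on the three whose class is not that of $n$. Since $\Lambda\ne0$, it is non-zero on the fourth. We now show that $n$ is minimal in each case.

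*The case $n=1$.* We have just shown that $\Lambda(1)\ne0$.

*The case of a prime $n\equiv3$ or $5\pmod8$.* Here $\Lambda$ vanishes on $\mathfrak m^2=\mathbb FXY$. By (3), $\Lambda(T_n)$ equals $\Lambda(X)$ or $\Lambda(Y)$ respectively, and this is non-zero.

*The case $n=\ell\ell'$ with $\ell\equiv3$ and $\ell'\equiv5\pmod 8$.* By (3) and $\mathfrak m^3=0$, we have $T_\ell T_{\ell'}=XY$. Since $n\equiv7\pmod 8$, we have $\Lambda(XY)\ne0$.

*The case of a prime $n\equiv7\pmod{16}$.* Again $\Lambda(XY)\neq 0$. Let $z:G_M\to(\mathbb Z/16)^\times$ be the cyclotomic character. If $z(\sigma)\equiv7\pmod8$, then (2) and (3) give
$$t(\sigma\tau^2)-t(\sigma)=\begin{cases}XY&\text{if }z(\tau)^2=9,\\0&\text{if }z(\tau)^2=1.\end{cases}$$
In a finite quotient through which $t$ and $z$ factor, write $\mathrm{Frob}_n=\iota\tau_1^2\cdots\tau_s^2$. Since $n\equiv-9\pmod{16}$, an odd number of the $\tau_i$ have $z(\tau_i)^2=9$. Hence $T_n=XY$.

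In every case (P1) shows that $n$ is minimal. ∎

*Proof of Theorem A.* The newforms $f_{\pm1}$ and $f_{\pm2}$ all have 2-power level, so we may assume that $d=n$. By Friedberg–Hoffstein with $S=\{2\}$, there is a positive squarefree $n_0\equiv n\pmod8$ with $L(f_{n_0},k)\ne0$.

Lemma 2.1 gives a form $g$ of 2-power level with $c(n_0)\neq0$. By (c) and Tate's theorem, $g$ satisfies the hypotheses of Theorem 4.1. Thus $c(n)\ne0$, and (b) gives $L(f_n,k)\ne0$. ∎

*Example.* The form attached to Ramanujan's $\Delta$ is
$$q-56q^4+120q^5-240q^8+9q^9+1440q^{12}-1320q^{13}-\cdots.$$
Here $v(c(5))=v(c(13))$, as Theorem 4.1 requires. Both coefficients are even, which shows why one must project before normalizing.

## 5. Coefficients at primes

The next result holds in any level, and $g$ need not be an eigenform.

**Theorem 5.1.** *Let $8\mid M$, and let $g=\sum c(n)q^n\in M_{k+1/2}(M,\chi)$ have algebraic coefficients. Let $n_0>1$ be squarefree and prime to $M$, with $c(n_0)\ne0$. Then there is a set of primes $\ell\nmid M$ of positive density for which $\ell n_0$ is a square modulo $M$ and*
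$$v(c(\ell))\le v(c(n_0)).$$

*Proof.* Multiply $M$ by a prime modulo which $n_0$ is a quadratic non-residue. Let $\Sigma$ be the square class of $n_0$ for this new modulus. Then $1\notin\Sigma$, so $\Lambda(1)=0$ in Proposition 3.1.

Let $W$ be the $\mathbb F$-span of the values of $t$. By (P2), $W$ is closed under multiplication and contains every $T_\ell$. Hence $A=\mathbb F+W$. Since $\Lambda\ne0$, there is a $\sigma$ with $\Lambda(t(\sigma))\ne0$.

By Chebotarev's theorem, $T_\ell=t(\sigma)$ for a set of primes of positive density. By (P1), these primes are minimal. ∎

We shall use the following observation. Suppose that $M$ is divisible by 8 and by every prime of $S$. If $e_0\in\mathcal C$ has sign $s$, and $\ell|e_0|$ is the square of a unit modulo $M$, then
$$s\ell=\ell^*\in\mathcal C.\tag{4}$$

*Proof of Theorem B(1).* By Friedberg–Hoffstein, choose $e_0\in\mathcal C$ with $|e_0|>1$ and $L(f_{e_0},k)\ne0$. Let $s$ be its sign. Apply Lemma 2.1 to the newform $f_s$ and $n_0=|e_0|$, and then apply Theorem 5.1. By (b) and (4), the resulting primes satisfy $\ell^*\in\mathcal C$ and $L(f_{\ell^*},k)\ne0$. ∎

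## 6. Theta elements of Heegner points: proof of Theorem B(2)

Let $k=1$ and $\varepsilon(\mathcal C)=-1$. Let $B$ be the quotient of $J_0(N)$ attached to $f$, and let $\varphi:X_0(N)\to B$ send $x$ to the image of $(x)-(\infty)$. Let $R$ be the ring of integers of $\overline{\mathbb Q}_2$.

The family obtained from $\mathcal C$ by reversing the sign has root number $+1$. By Friedberg–Hoffstein it contains a $d$ with $|d|>1$ and $L(f_d,1)\ne0$. Fix this $d$. By the same theorem with $S$ enlarged, choose $e_0\in\mathcal C$ prime to $d$, with $|e_0|>1$ and $L'(f_{e_0},1)\ne0$.

For $e\in\mathcal C$ prime to $d$, put
$$D=de<0,\qquad K_e=\mathbb Q(\sqrt D),\qquad L_e=\mathbb Q(\sqrt d,\sqrt e).$$
Then $D\equiv1\pmod8$ is a fundamental discriminant, the units of $K_e$ are $\pm1$, and every prime of $S$ splits in $K_e$.

Let $\nu$ be the genus character of $L_e/K_e$. It satisfies $\nu(\mathfrak a)=\big(\frac{\mathrm N\mathfrak a}{|d|}\big)$ for ideals $\mathfrak a$ prime to $d$. We have
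$$L'(f/K_e,\nu,1)=L(f_d,1)\,L'(f_e,1).\tag{5}$$

### Step 1. Invariants of an endomorphism

Work over $\overline{\mathbb Q}$, or over its residue field at a prime not dividing $2Nd$. For each $p\mid d$, fix a primitive $p$-th root of unity $\zeta_p\in\overline{\mathbb Q}$.

Let $x=(E,C)$ be an elliptic curve with a cyclic subgroup of order $N$, and let $\operatorname{End}(x)$ be the ring of endomorphisms preserving $C$. Let $\mathcal L_x$ be the set of elements of trace zero in $1+2\operatorname{End}(x)$. To $b\in\mathcal L_x$ attach three invariants.

- $\partial(b)$ is the scalar by which $b$ acts on $\operatorname{Lie}E$. It satisfies $\partial(b)^2=-\deg b$.
- $\beta(b)=2\gamma+1\in\mathbb Z/2N$, where $(b-1)/2$ acts on $C$ as $\gamma\in\mathbb Z/N$.
- $w(b)=\prod_{p\mid d}w_p(b)$. Here $w_p(b)=0$ unless $b$ acts on $E[p]$ as a non-zero nilpotent. In that case choose $P\in E[p]$ with $bP\ne0$, write the Weil pairing as $\langle P,bP\rangle=\zeta_p^{a}$, and put $w_p(b)=\big(\frac ap\big)$. Changing $P$ multiplies $a$ by a non-zero square.

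For an integer $u$ prime to $2Nd$,
$$\partial(ub)=u\,\partial(b),\qquad\beta(ub)=u\,\beta(b),\qquad w(ub)=\Big(\frac u{|d|}\Big)w(b).\tag{6}$$

### Step 2. The theta elements

Fix a square root $\sqrt D$. Let $\mathcal H_{e,\beta}$ be the set of isomorphism classes of pairs $(x,b)$ over $\overline{\mathbb Q}$ with $b\in\mathcal L_x$, $\partial(b)=\sqrt D$ and $\beta(b)=\beta$.

This set is empty unless $\beta^2\equiv D\pmod{4N}$. Such $\beta$ exist and are units. For each of them, $\mathcal H_{e,\beta}$ is the usual set of Heegner points of discriminant $D$ and orientation $\beta$. It is a torsor under $\mathrm{Cl}(K_e)=\operatorname{Gal}(H/K_e)$, where $H$ is the Hilbert class field. A base point $x_0$ defines the theta element
$$\Theta_{e,\beta}=\sum_{\sigma\in\operatorname{Gal}(H/K_e)}\varphi(x_0^\sigma)\,[\sigma].$$

An ideal $\mathfrak a$ prime to $Nd$ acts through an isogeny of degree $\mathrm N\mathfrak a$ that commutes with $b$. This isogeny raises Weil pairings to the power $\mathrm N\mathfrak a$, so it multiplies $w(b)\in\{\pm1\}$ by $\nu(\mathfrak a)$. Therefore
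$$y_{e,\beta}:=\sum_{(x,b)\in\mathcal H_{e,\beta}}w(b)\,\varphi(x)=\pm\nu(\Theta_{e,\beta}).$$
This point lies in $B(L_e)$, and $\operatorname{Gal}(L_e/K_e)$ acts on it by $\nu$.

The Gross–Zagier formula [GZ2, Thm. I.6.3] expresses $L'(f/K_e,\nu,1)$ as a non-zero multiple of the height of the $f$-component of this point. With (5), it gives, for $\beta^2\equiv D\pmod{4N}$,
$$y_{e,\beta}\text{ has infinite order}\iff L'(f_e,1)\ne0.\tag{7}$$

By Fourier inversion, we can fix a character $\omega$ of $(\mathbb Z/2N)^\times$ such that
$$Y_e:=\sum_\beta y_{e,\beta}\otimes\omega(\beta)\in B(L_e)\otimes_{\mathbb Z}R$$
is non-torsion for $e=e_0$.

Fix an odd prime $p_0\nmid N$. All residue degrees in $L_e$ are at most 2, so $B(L_e)[2^\infty]$ injects into $B(\mathbb F_{p_0^2})$. Hence there is an $m$, independent of $e$, such that
$$2^m\text{ kills the torsion of }B(L_e)\otimes R.\tag{8}$$

### Step 3. An inert prime that detects $Y_{e_0}$

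**Lemma 6.1.** *There are a prime $r\notin S$ inert in $K_{e_0}$, a prime $\mathfrak r$ of $\overline{\mathbb Q}$ above $r$, an integer $j$, and a homomorphism $\lambda:B(\mathbb F_{r^2})\to\mathbb Z/2^j$ such that*
$$2^m\lambda(\overline Y_{e_0})\ne0\quad\text{in }R/2^jR.$$
*Here the bar denotes reduction modulo $\mathfrak r$, and $\lambda$ is extended $R$-linearly.*

*Proof.* Write $L=L_{e_0}$ and $Y=Y_{e_0}$. Let $\mathcal T$ be the 2-adic Tate module of $B$, and put $V=\mathcal T\otimes\overline{\mathbb Q}_2$. Put $L_\infty=L(B[2^\infty])$ and $\mathcal G=\operatorname{Gal}(\overline{\mathbb Q}/L_\infty)$.

Each $y\in B(L)$ has a Kummer homomorphism $\kappa_y:\mathcal G\to\mathcal T$. Extend this construction linearly in $y$. By Bogomolov's theorem [Bo], $\operatorname{Gal}(L_\infty/L)$ contains a non-trivial homothety, so $H^1(L_\infty/L,V)=0$. By Kummer theory and inflation–restriction, $y\mapsto\kappa_y$ is therefore injective on $B(L)\otimes\overline{\mathbb Q}_2$. For $\gamma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ we have
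$$\kappa_{\gamma y}(\gamma\tau\gamma^{-1})=\gamma\,\kappa_y(\tau).\tag{9}$$

In $B(L)\otimes\overline{\mathbb Q}_2$, write $Y=Y^++Y^-$ with $\iota Y^\pm=\pm Y^\pm$. Choose a sign $s$ with $Y^s\ne0$. The group $\operatorname{Gal}(L/\mathbb Q)$ is generated by $\iota$ and $\operatorname{Gal}(L/K_{e_0})$, so it acts on $Y^s$ by a character. By (9), the span of $\kappa_{Y^s}(\mathcal G)$ is a non-zero Galois-stable subspace of $V$.

The representation $V$ is a direct sum of irreducible odd two-dimensional representations [Ri]. So $\iota$ has both eigenvalues on this subspace, and there is a $\tau\in\mathcal G$ with $(1+s\iota)\kappa_{Y^s}(\tau)\ne0$.

Put $\sigma=\iota\tau$. Then $\sigma^2=(\iota\tau\iota^{-1})\tau\in\mathcal G$, and (9) gives
$$\kappa_Y(\sigma^2)=(1+\iota)\kappa_{Y^+}(\tau)+(1-\iota)\kappa_{Y^-}(\tau).$$
The two terms lie in different eigenspaces of $\iota$, so the sum is non-zero. Choose $j$ with $2^m\kappa_Y(\sigma^2)\notin2^j(\mathcal T\otimes R)$.

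By Chebotarev's theorem, choose $\mathfrak r$, above a prime $r\notin S$ not dividing $de_0$, whose Frobenius equals $\sigma$ on the finite Galois extension $L(2^{-j}B(L))$ of $\mathbb Q$. Since $\sigma$ acts as $\iota$ on $L$, the prime $r$ is inert in $K_{e_0}$.

The square of Frobenius fixes $L$ and $B[2^j]$. Thus $P\mapsto(\mathrm{Frob}_r^2-1)(2^{-j}P)$ is a well-defined homomorphism $B(\mathbb F_{r^2})\to B[2^j]$. It sends $\bar y$ to $\kappa_y(\sigma^2)\bmod 2^j$. Take for $\lambda$ a suitable coordinate of this homomorphism. ∎

### Step 4. The theta elements as Fourier coefficients

Every supersingular point $x$ of $X_0(N)$ modulo $r$ is defined over $\mathbb F_{r^2}$. For each of them, choose an integer $u_x$ with
$$u_x\equiv2^m\lambda(\varphi(x))\pmod{2^j}.$$
Choose a character $\eta$ of $\mathbb F_{r^2}^\times$ such that the Dirichlet character $\psi(u)=\big(\frac u{|d|}\big)\omega(u)\eta(u)$ is even. Extend $\omega$ and $\eta$ by zero, and define
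$$\Phi(b)=w(b)\,\omega(\beta(b))\,\eta(\partial(b)),\qquad
\vartheta=\sum_{x\text{ supersingular}}\frac{u_x}{\#\operatorname{Aut}(x)}\sum_{b\in\mathcal L_x}\Phi(b)\,q^{\deg b}.$$

The ring $\operatorname{End}(x)$ is an Eichler order of level $N$ in the definite quaternion algebra of discriminant $r$. Its elements of trace zero form a positive definite ternary lattice. These lattices are rationally isometric as $x$ varies.

Extended by zero to this lattice, $\Phi$ is periodic modulo $2N|d|r$. By (6), it satisfies $\Phi(ub)=\psi(u)\Phi(b)$ for $u$ prime to $2Ndr$. By the transformation law for theta series [Sh, Prop. 2.1], $\vartheta$ is a modular form of weight $3/2$ with character, of level dividing a power of $2Ndr$.

Let $c(n)$ be the coefficient of $q^{|d|n}$ in $\vartheta$. By [Sh, Prop. 1.5],
$$g=\sum c(n)q^n\in M_{3/2}(M,\chi)$$
for some character $\chi$. We may take $8\mid M$, with the primes dividing $M$ exactly those in $S$ and those dividing $dr$. The coefficients of $g$ are algebraic.

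**Lemma 6.2.** *If $e\in\mathcal C$ is prime to $d$, and $r$ is inert in $K_e$, then*
$$c(|e|)\equiv\eta(\sqrt D\bmod\mathfrak r)\cdot2^m\lambda(\overline Y_e)\pmod{2^jR}.$$

*Proof.* An element $b\in\mathcal L_x$ of degree $|D|$ has $\partial(b)=\pm\sqrt D\bmod\mathfrak r$. The map $b\mapsto-b$ exchanges these two distinct values, and it preserves $\Phi$ because $\psi$ is even.

The group $\operatorname{Aut}(x)$ acts on these $b$ by conjugation and preserves all three invariants. Its stabilizers are $\mathcal O_{K_e}^\times=\{\pm1\}$. Hence
$$c(|e|)=\eta(\sqrt D\bmod\mathfrak r)\sum u_x\,w(b)\,\omega(\beta(b)),$$
where the sum runs over the isomorphism classes of supersingular pairs $(x,b)$ with $\deg b=|D|$ and $\partial(b)=\sqrt D\bmod\mathfrak r$.

Since $r$ is inert, curves with CM by $\mathcal O_{K_e}$ have supersingular reduction. Conversely, by Deuring's lifting theorem [GZ1, Prop. 2.7], a supersingular curve with an action of $\mathcal O_{K_e}$, normalized on the Lie algebra as above, lifts uniquely together with that action. The subgroup $C$ lifts uniquely because $r\nmid N$.

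So reduction modulo $\mathfrak r$ is a bijection from $\bigsqcup_\beta\mathcal H_{e,\beta}$ to the index set of the sum. It preserves $\beta$ and $w$ and commutes with $\varphi$. The congruence now follows from the definitions of $u_x$ and $Y_e$. ∎

### Step 5. Conclusion

Lemmas 6.1 and 6.2 give $v(c(|e_0|))<j$. The integer $|e_0|>1$ is squarefree and prime to $M$. By Theorem 5.1, there is a set of primes $\ell\nmid M$ of positive density such that $\ell|e_0|$ is a square modulo $M$ and $v(c(\ell))<j$.

For such a prime, $e=\ell^*$ lies in $\mathcal C$ by (4). Since $ee_0$ is a square modulo $r$, the prime $r$ is inert in $K_e$. Lemma 6.2 gives $2^mY_e\ne0$, so $Y_e$ is non-torsion by (8). Hence some $y_{e,\beta}$ has infinite order, and (7) gives $L'(f_e,1)\ne0$. ∎

## 7. The theta elements of Hsieh and Yamana

Let $F\ne0$ be a Siegel cusp form of degree two, level one and even weight $\kappa$. Its Fourier coefficients $a(T)$ are indexed by positive definite integral binary quadratic forms $T$. For a prime $\ell\equiv3\pmod4$, the theta element of conductor one, before stabilization, is
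$$\Theta_\ell(F)=\sum_{[T]\in\mathrm{Cl}(-\ell)}a(T)\,[T].$$

Saha [Sa] proved that $a(T)\ne0$ for some $T$ of odd squarefree discriminant. Böcherer and Das [BD] obtained prime discriminants for forms of odd degree. We obtain them in degree two.

**Theorem C.**

1. *The primes $\ell$ with $\Theta_\ell(F)\ne0$ have positive lower density.*
2. *Suppose that $F$ is an eigenform and not a Saito–Kurokawa lift. Suppose that its coefficients are algebraic, with $v(a(T))\ge0$ for all $T$ and $v(a([1,1,1]))=0$. Then the primes $\ell$ for which the spinor value $L(\frac12,F\otimes\chi_{-\ell})$ is non-zero have positive lower density.*

*Proof.* Let $p$ be 1 or a prime. By [EZ, Thms. 2.2, 5.4, 5.6], the coefficient $a([m,b,p])$ depends only on $4mp-b^2$, and
$$h_p=\sum_{n>0}\ \sum_{\substack{b\bmod 2p\\ b^2\equiv-n\ (4p)}}a\Big(\Big[\frac{n+b^2}{4p},b,p\Big]\Big)q^n$$
is a modular form of weight $\kappa-\frac12$ on $\Gamma_0(4p)$.

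(1) Take $T$ as in Saha's theorem, of discriminant $-n_0$. It is primitive, so it represents a prime $p\nmid2n_0$. Then the $n_0$-th coefficient of $h_p$ is non-zero.

Choose a $\overline{\mathbb Q}$-linear map $\mathbb C\to\overline{\mathbb Q}$ that does not kill this coefficient. Applying it to all coefficients of $h_p$ gives a modular form with algebraic coefficients. By Theorem 5.1, the $\ell$-th coefficient of $h_p$ is non-zero for a set of primes of positive density. For these primes $\Theta_\ell(F)\neq0$.

(2) Apply Theorem 5.1 to $h_1$ with $n_0=3$. For a set of primes $\ell\equiv3\pmod8$ of positive density, the coefficient of the principal form of discriminant $-\ell$ is a 2-adic unit.

The group $\mathrm{Cl}(-\ell)$ has odd order. Inverse classes have equal coefficients, because $\kappa$ is even. Hence $\sum_{[T]}a(T)$ is congruent modulo 2 to the coefficient of the principal form, and is non-zero.

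By Böcherer's conjecture, proved by Furusawa and Morimoto [FM], $\big|\sum_{[T]}a(T)\big|^2$ is a non-zero multiple of $L(\frac12,F)\,L(\frac12,F\otimes\chi_{-\ell})$. ∎

## References

[BD] S. Böcherer, S. Das, *On fundamental Fourier coefficients of Siegel modular forms*, J. Inst. Math. Jussieu 21 (2022).

[Be] J. Bellaïche, *Une représentation galoisienne universelle attachée aux formes modulaires modulo 2*, C. R. Math. 350 (2012).

[BF] O. Balkanova, D. Frolenkov, *Moments of L-functions and the Liouville–Green method*, J. Eur. Math. Soc. 23 (2021).

[Bo] F. Bogomolov, *Sur l'algébricité des représentations ℓ-adiques*, C. R. Acad. Sci. Paris 290 (1980).

[BT] A. Burungale, Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field*, arXiv:2611.11566.

[CF] J. B. Conrey, D. Farmer, *Hecke operators and the nonvanishing of L-functions*, in Topics in Number Theory, Kluwer, 1999.

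[CLTZ] J. Coates, Y. Li, Y. Tian, S. Zhai, *Quadratic twists of elliptic curves*, arXiv:1312.3884.

[CW] M. Chida, S. Wakatsuki, *Non-vanishing theorems for prime twists of some modular L-functions*, arXiv:2310.19496.

[EZ] M. Eichler, D. Zagier, *The Theory of Jacobi Forms*, Birkhäuser, 1985.

[FH] S. Friedberg, J. Hoffstein, *Nonvanishing theorems for automorphic L-functions on GL(2)*, Ann. of Math. 142 (1995).

[FM] M. Furusawa, K. Morimoto, *Refined global Gross–Prasad conjecture on special Bessel periods and Böcherer's conjecture*, J. Eur. Math. Soc. 23 (2021).

[GM] A. Ghitza, A. McAndrew, *Experimental evidence for Maeda's conjecture on modular forms*, arXiv:1207.3480.

[Gr] B. Gross, *Heights and the special values of L-series*, CMS Conf. Proc. 7 (1987).

[GZ1] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

[GZ2] B. Gross, D. Zagier, *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986).

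[HL] J. Hoffstein, W. Luo, *Nonvanishing of L-series and the combinatorial sieve*, Math. Res. Lett. 4 (1997).

[HS] M. Hamdar, C. Sabuncu, *Ranks of elliptic curves twisted by quadratic forms*, arXiv:2607.13000.

[HY] M.-L. Hsieh, S. Yamana, *Bessel periods and anticyclotomic p-adic spinor L-functions*, arXiv, 2018.

[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic L-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).

[KL] D. Kriz, C. Li, *Prime twists of elliptic curves*, arXiv:1710.00294.

[KZ] W. Kohnen, D. Zagier, *Values of L-series of modular forms at the center of the critical strip*, Invent. Math. 64 (1981).

[Lu] W. Luo, *Nonvanishing of the central L-values with large weight*, Adv. Math. 285 (2015).

[NS] J.-L. Nicolas, J.-P. Serre, *Formes modulaires modulo 2: structure de l'algèbre de Hecke*, C. R. Math. 350 (2012).

[OA] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint, 2026, github.com/openai/math.

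[OS] K. Ono, C. Skinner, *Non-vanishing of quadratic twists of modular L-functions*, Invent. Math. 134 (1998).

[Ri] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601 (1977).

[Sa] A. Saha, *Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients*, Math. Ann. 355 (2013).

[Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).

[SS] J.-P. Serre, H. Stark, *Modular forms of weight 1/2*, Lecture Notes in Math. 627 (1977).

[Ta] J. Tate, *The non-existence of certain Galois extensions of Q unramified outside 2*, Contemp. Math. 174 (1994).

[Va] V. Vatsal, *Special values of anticyclotomic L-functions*, Duke Math. J. 116 (2003).

[W1] J.-L. Waldspurger, *Correspondance de Shimura*, J. Math. Pures Appl. 59 (1980).

[W2] J.-L. Waldspurger, *Correspondances de Shimura et quaternions*, Forum Math. 3 (1991).
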